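\documentclass[a4paper,oneside]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calM}{\mathcal M}
\newcommand{\calV}{\mathcal V}
\newcommand{\calE}{\mathcal E}
\newcommand{\calB}{\mathcal B}
\newcommand{\sE}{\mathsf E}
\newcommand{\sT}{\mathsf T}
\newcommand{\sN}{\mathsf N}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Div}{div}

\title[Dimension-free inequalities in the full range]{Dimension-free variational and maximal inequalities\\ for convex bodies in the full range $1<p<\infty$}
\author{Claude}
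\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that for $r>2$ the $r$-variations of the Hardy--Littlewood averages over a symmetric convex body in $\RR^d$ are bounded on $L^p$ for every $p\in(1,\infty)$, uniformly in the body and the dimension. The same holds for jumps and for the maximal function. The ranges known before were $3/2<p<4$ for variations and jumps, and $p>3/2$ for the maximal function.
\end{abstract}

\maketitle

\section{Introduction}

The aim of this paper is to remove the restriction $3/2<p<4$ from the dimension-free variational inequality of Bourgain, Mirek, Stein and Wr\'obel \cite{BMSW}.

A convex body is a non-empty bounded open convex set $G\subset\RR^d$. We call it \emph{centered} if its barycenter is the origin, as is the case when $G$ is symmetric. For $t>0$ and $f\in L^1_{\rm loc}(\RR^d)$ put
\[
M_t^Gf(x)=\frac1{|G|}\int_Gf(x-ty)\dd y .
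\]
The $r$-variation of a function $t\mapsto\mathfrak a_t$ on $Z\subseteq(0,\infty)$ is
\[
V_r(\mathfrak a_t:t\in Z)=\sup\Big(\sum_{j=1}^J|\mathfrak a_{t_j}-\mathfrak a_{t_{j-1}}|^r\Big)^{1/r},
\]
where the supremum runs over finite sequences $t_0<\dots<t_J$ in $Z$. The jump counting function $N_\lambda(\mathfrak a_t:t\in Z)$ is the supremum of those $J$ for which some such sequence has all increments at least $\lambda$ in modulus.

Our main result proves the conjecture stated in the introduction of \cite{BMSW}.

\begin{theorem}\label{thm:var}
For $p\in(1,\infty)$ and $r\in(2,\infty)$ there is $C_{p,r}>0$ such that for every $d$, every centered convex body $G\subset\RR^d$ and every $f\in L^p(\RR^d)$,
\[
\big\|V_r\big(M_t^Gf:t>0\big)\big\|_{L^p}\le C_{p,r}\|f\|_{L^p}.
\]
\end{theorem}

For $p\le3/2$ even the following consequence is new.

\begin{theorem}\label{thm:max}
For $p\in(1,\infty]$ there is $C_p>0$ such that for every $d$, every centered convex body $G\subset\RR^d$ and every $f\in L^p(\RR^d)$,
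\[
\big\|\sup_{t>0}|M_t^Gf|\big\|_{L^p}\le C_p\|f\|_{L^p}.
\]
\end{theorem}

We also obtain the endpoint statement corresponding to $r=2$.

\begin{theorem}\label{thm:jump}
For $p\in(1,\infty)$ there is $C_p>0$ such that for all $d$, $G$, $f$ as above and all $\lambda>0$,
\[
\big\|\lambda N_\lambda\big(M_t^Gf:t>0\big)^{1/2}\big\|_{L^p}\le C_p\|f\|_{L^p}.
\]
\end{theorem}

The ranges are optimal. The condition $r>2$ is necessary, see \cite{JSW}. At $p=1$ even the weak type constants of the maximal function are unbounded for cubes \cite{Al}.

\medskip

The subject began with Stein's proof of Theorem \ref{thm:max} for Euclidean balls \cite{St2}. General symmetric bodies were treated by Bourgain for $p\ge2$ \cite{B1}, and then by Bourgain \cite{B2} and Carbery \cite{Car} for $p>3/2$. All $p>1$ were reached for $\ell^q$ balls, by M\"uller \cite{Mu} when $q<\infty$ and by Bourgain \cite{B3} when $q=\infty$; see the survey \cite{DGM}. For symmetric bodies, Theorem \ref{thm:var} was proved in \cite{BMSW} when $3/2<p<4$, and for all $p\in(1,\infty)$ when the times are dyadic or $G$ is an $\ell^q$ ball. Mirek, Stein and Zorin-Kranich \cite{MSZ2} proved Theorem \ref{thm:jump} in the same cases. Recent papers such as \cite{MSW,WN} concern discrete averages or special kernels. To our knowledge the ranges $p>3/2$ and $3/2<p<4$ have remained the best ones for general bodies.

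\medskip

We now outline the proof. The known ranges come from interpolating an $L^2$ estimate with trivial bounds on $L^1$ and $L^\infty$. We replace the trivial bounds by a weighted inequality. If $T_R$ is the part of $M_1^G$ at frequency $R$, then
\begin{equation}\label{eq:idea}
\int|T_Rf|^2w\lesssim_\delta R^{-1+\delta}\int|f|^2\calM w ,
\end{equation}
where $\calM$ is a maximal operator of the same kind as the one under study. The exponent in \eqref{eq:idea} is just good enough for a bootstrap in the manner of \cite{NSW,DR}, which lowers the threshold for $p$ through the values $2,4/3,8/7,\dots$.

As in \cite{Mu,B3}, the gain comes from differentiating the density. For the cube smoothed at scale $1/R$, the Fisher information is $O(R)$ in every direction. This fails for general bodies, for example along the axis of a cone. In Section \ref{sec:3} we show that it becomes true once the constant directions are slightly bent, in a way that depends on the point. The tools are Eldan's stochastic localization \cite{El} and the parallel coupling of Klartag and Lehec \cite{KL}. The entropy computation there is of the type used in \cite{Le,EM}. Section \ref{sec:4} derives \eqref{eq:idea}, and Section \ref{sec:5} contains the bootstrap. We do not use the slicing, thin-shell or KLS theorems.

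\subsection{Applications}
Let $(T_1^t),\dots,(T_d^t)$ be commuting measure-preserving flows on a $\sigma$-finite space, let $G$ be symmetric, and put
\[
A_t^Gf(x)=\frac1{|G|}\int_Gf\big(T_1^{ty_1}\cdots T_d^{ty_d}x\big)\dd y .
\]
The transference principle \cite[Proposition 5.1]{BMSW} carries Theorem \ref{thm:var} over to $A_t^G$, for all $p\in(1,\infty)$ and $r\in(2,\infty)$ and with the same constant.

\subsection{Notation and basic reductions}
The theorems are invariant under linear changes of variables. We therefore assume that the uniform probability measure $\mu_G$ on $G$ has mean zero and covariance $I$. By Fatou's lemma it suffices to consider Schwartz functions.

We write $\widehat\nu(\xi)=\int e^{-i\xi\cdot y}\dd\nu(y)$ and $\nu(\phi)=\int\phi\dd\nu$. The image of $\nu$ under $y\mapsto ty$ is $\nu^{(t)}$, so that $M_t^Gf=\mu_G^{(t)}*f$. The centered Gaussian measure with covariance $\Gamma$ is $\gamma_\Gamma$, and $\gamma_s=\gamma_{sI}$. We identify a multiplier with its operator. The orthogonal projection onto a subspace $E$ is $\pi_E$. For matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_\HS$ the Hilbert--Schmidt norm. Matrix-valued functions are measured pointwise in the latter.

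Constants implicit in $\lesssim$ may depend on the fixed parameters $p,r,q,\varrho,\delta,\eta,\kappa$ and on integers chosen in terms of them. They never depend on $d$, on the measures, on weights, or on the frequency scale.

\section{Useful tools}

\subsection{Variations and the Poisson semigroup}
For continuous $\mathfrak a$ we have, by \cite[Lemma 2.1]{BMSW},
\begin{equation}\label{eq:RM}
V_2(\mathfrak a_t:t\in[1,2])\le\sqrt2\sum_{l\ge0}\Big(\sum_{k=0}^{2^l-1}|\mathfrak a_{1+(k+1)2^{-l}}-\mathfrak a_{1+k2^{-l}}|^2\Big)^{1/2}.
\end{equation}
Let $P_t$ be the Poisson semigroup, with multiplier $e^{-t|\xi|}$, and let $S_n=P_{2^{n-1}}-P_{2^n}$. Then $\sum_{n\in\ZZ}S_nf=f$ in $L^2$. For $p\in(1,\infty)$ and $r>2$, each of the functions
\begin{equation}\label{eq:Poisson}
\sup_{t>0}|P_tf|,\quad\Big(\sum_{n}|S_nf|^2\Big)^{1/2},\quad V_r(P_{2^n}f:n\in\ZZ),\quad\lambda N_\lambda(P_{2^n}f:n\in\ZZ)^{1/2}
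\end{equation}
has $L^p$ norm $\lesssim\|f\|_{L^p}$. See \cite{St1,JR} and \cite[Section 2.3]{BMSW} for the first three, and \cite{MSZ1,MSZ2} for the last.

For a probability measure $\nu$ define
\[
\calV_\nu f=\Big(\sum_{n\in\ZZ}|\nu^{(2^n)}*f-P_{2^n}f|^2+\sum_{n\in\ZZ}V_2\big(\nu^{(t)}*f:t\in[2^n,2^{n+1}]\big)^2\Big)^{1/2}.
\]
The function equal to $\nu^{(t)}*f-P_{2^n}f$ for $t\in[2^n,2^{n+1})$ has supremum and $2$-variation $\lesssim\calV_\nu f$. Hence
\begin{equation}\label{eq:compare}
\begin{split}
\sup_{t>0}|\nu^{(t)}*f|&\lesssim\sup_{t>0}|P_tf|+\calV_\nu f,\\
V_r(\nu^{(t)}*f:t>0)&\lesssim V_r(P_{2^n}f:n\in\ZZ)+\calV_\nu f,\\
\lambda N_\lambda(\nu^{(t)}*f:t>0)^{1/2}&\lesssim\lambda N_{\lambda/2}(P_{2^n}f:n\in\ZZ)^{1/2}+\calV_\nu f .
\end{split}
\end{equation}

\subsection{Weighted norms}
A weight is a measurable function bounded above and below by positive constants. For a probability measure $\nu$ and $\varrho>1$ set
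\[
W_{\nu,\varrho}w(x)=\Big(\int w(x+y)^\varrho\dd\nu(y)\Big)^{1/\varrho}.
\]
Let $\|T\|_{\nu,\varrho}$ be the least $C$ such that
\[
\int|Tf|^2w\le C^2\int|f|^2\,W_{\nu,\varrho}w
\]
for all $f$ and all weights $w$. This quantity is unchanged when one linear change of variables is applied to both $T$ and $\nu$.

\begin{lemma}\label{lem:w}
\begin{enumerate}[(i)]
\item $\|\widehat\nu\|_{\nu,\varrho}\le1$, and $\|T_1T_2\|_{\nu_1*\nu_2,\varrho}\le\|T_1\|_{\nu_1,\varrho}\|T_2\|_{\nu_2,\varrho}$.
\item If $T$ and $\nu$ are random and $\|T\|_{\nu,\varrho}\le C$ almost surely, then $\|\EE T\|_{\EE\nu,\varrho}\le C$. If $\nu'\ge c\nu$ with $0<c\le1$, then $\|T\|_{\nu',\varrho}\le c^{-1/2}\|T\|_{\nu,\varrho}$.
\item The operators $f\mapsto\nabla\gamma_s*f$ and $\Phi\mapsto\Div\gamma_s*\Phi$, also on Hilbert space valued functions, have norm $\|\cdot\|_{\gamma_s,\varrho}\lesssim s^{-1/2}$. Consequently, for matrices $K_1,\dots,K_m$,
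\[
\Big\|e^{-s|\xi|^2/2}\prod_{i=1}^m\langle K_i\xi,\xi\rangle\Big\|_{\gamma_s,\varrho}\lesssim_m s^{-m}\prod_{i=1}^m\|K_i\|.
\]
\item With $\vartheta=\varrho^{-1/2}$ we have $\|T\|_{\nu,\varrho}\le\|T\|_{\nu,\sqrt\varrho}^{\vartheta}\,\|T\|_{L^2\to L^2}^{1-\vartheta}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (i) and (ii) follow from Jensen's inequality and the identity $W_{\nu_2,\varrho}W_{\nu_1,\varrho}=W_{\nu_1*\nu_2,\varrho}$.

For (iii), let $\mathbf g$ be a standard Gaussian vector and let $\|\Theta\|_\HS=1$. Then
\[
\langle\Theta,\nabla\gamma_s*f(x)\rangle=s^{-1/2}\,\EE\langle\Theta\mathbf g,f(x+\sqrt s\,\mathbf g)\rangle,
\]
and all moments of $|\Theta\mathbf g|$ are bounded. The Cauchy--Schwarz and H\"older inequalities give
\[
|\nabla\gamma_s*f|^2\le s^{-1}\gamma_s*|f|^2,\qquad
|\nabla\gamma_s*f|^2\lesssim s^{-1}\big(\gamma_s*(|f|^2/w)\big)W_{\gamma_s,\varrho}w .
\]
The first bound is the claim for the gradient. The second says that the gradient maps $L^2(1/w)$ to $L^2(1/W_{\gamma_s,\varrho}w)$ with norm $\lesssim s^{-1/2}$, which is dual to the claim for the divergence. For the product, split $\gamma_s$ into $2m$ equal factors and use (i).

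Part (iv) is interpolation with change of measure \cite{SW}, since $(W_{\nu,\sqrt\varrho}\,w)^\vartheta=W_{\nu,\varrho}(w^\vartheta)$.
\end{proof}

\subsection{Log-concave measures and stochastic localization}
We use the following standard facts \cite{BL,BGVV}. For a log-concave probability measure, all $L^q$ norms of an affine function are comparable, and
\begin{equation}\label{eq:decay}
|\widehat\mu(\xi)|\lesssim\langle\Cov(\mu)\xi,\xi\rangle^{-1/2}.
\end{equation}
If $\mu=e^{-U}\dd y$ with $U$ smooth and strongly convex, the Cram\'er--Rao and Brascamp--Lieb inequalities read
\begin{equation}\label{eq:BL}
\mu(\nabla^2U)^{-1}\le\Cov(\mu)\le\mu\big((\nabla^2U)^{-1}\big).
\end{equation}
Call $\mu=e^{-U}\dd y$ \emph{$c$-strongly log-concave} if $U-c|y|^2/2$ is convex. Then $\operatorname{Var}_\mu\phi\le c^{-1}\mu(|\nabla\phi|^2)$, and the marginals of $\mu$ are $c$-strongly log-concave. Moreover, $\mu*\gamma_s$ has a smooth potential whose Hessian lies between $\frac c{1+cs}I$ and $\frac1sI$.

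Let $\mu$ be $c$-strongly log-concave. Let $\mu_{t,\theta}$ be the probability measure proportional to $e^{\theta\cdot y-t|y|^2/2}\mu$, and let $a(t,\theta)$ be its barycenter. The derivative of $a(t,\cdot)$ is a covariance matrix, so
\begin{equation}\label{eq:lip}
|a(t,\theta)-a(t,\theta')|\le(c+t)^{-1}|\theta-\theta'| .
\end{equation}
Given a Brownian motion $B$ with filtration $(\calF_t)$, solve $\mathrm d\theta_t=a(t,\theta_t)\dd t+\mathrm dB_t$ with $\theta_0=0$. The process $\mu_t=\mu_{t,\theta_t}$ is the \emph{localization of $\mu$ driven by $B$}. We denote its barycenter by $a_t$ and its covariance by $\Sigma_t$.

The limit $X=\lim_{t\to\infty}a_t$ exists, has law $\mu$, and has conditional law $\mu_t$ given $\calF_t$. For Lipschitz $\phi$,
\begin{equation}\label{eq:mart}
\phi(X)=\mu(\phi)+\int_0^\infty\Cov_{\mu_t}(\phi,y)\dd B_t,\qquad\frac{\mathrm d}{\mathrm dt}\EE\Sigma_t=-\EE\Sigma_t^2 .
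\end{equation}
See \cite[Section 4]{KP} and \cite[Section 2]{KL}; the Lipschitz bound \eqref{eq:lip} takes the place of compact support. Finally, by \cite{GSV}, the differential entropy of $\mu$ is
\begin{equation}\label{eq:ent}
h(\mu)=\frac d2\log(2\pi e)+\frac12\int_0^\infty\Big(\EE\Tr\Sigma_t-\frac d{1+t}\Big)\dd t .
\end{equation}

\section{Directions of small Fisher information}\label{sec:3}

In this section $R\ge2$, $\eta\in(0,1]$ and $L=2R^\eta$, so that $\log R\lesssim L^{1/2}$. We fix a probability measure $\mu=e^{-U}\dd y$ with $U$ smooth and
\begin{equation}\label{eq:hess}
I\le\nabla^2U\le R^2I .
\end{equation}
Let $\Sigma\le I$ be its covariance, and let $\mu_t$ be its localization driven by $B$. Put
\[
\Pi_t=I-t\Sigma_t,\qquad J=RI+\mu_R(\nabla^2U).
\]
Thus $J$ is the Fisher information matrix of $\mu_R$. Integration by parts gives $\mu(\nabla U)=0$ and $\Cov_{\mu_t}(\nabla U,y)=\Pi_t$. By \eqref{eq:mart} and \eqref{eq:BL},
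\begin{equation}\label{eq:Pi}
\nabla U(X)=\int_0^\infty\Pi_t\dd B_t,\qquad\frac{\mu_t(\nabla^2U)}{t+R^2}\le\Pi_t\le\frac{R^2}{t+R^2}I .
\end{equation}

\subsection{A single subspace}
The trivial bound for $J$ is of order $R^2$. The next proposition finds, above any subspace, directions in which $J$ is on average of order about $R$.

\begin{proposition}\label{prop:level}
For every subspace $E\subseteq\RR^d$ of dimension $n$ there is an $\calF_R$-measurable linear map $A:E\to\RR^d$ such that $\|A\|\le2L$, $\|\pi_EA\|\le2$,
\begin{equation}\label{eq:cost}
\EE\Tr(A^*JA)\lesssim L^3Rn,
\end{equation}
and, for all $\xi\in E$ and $q\in[2,\infty)$,
\begin{equation}\label{eq:approx}
\big(\EE|A^*\xi-\pi_E\Sigma\xi|^q\big)^{1/q}\lesssim L^{-1}|\xi| .
\end{equation}
\end{proposition}

\begin{proof}
We construct a second sample $Y$ of $\mu$ whose $E$-component is almost independent of $X$, and which is otherwise close to $X$. The map $A$ will be the linear response of $Y$ to its $E$-component.

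\smallskip\noindent\emph{Step 1: the coupling.}
Let $\ell=L^2-1$ and $D=I+(L-1)\pi_E$, so that $D^2=I+\ell\pi_E$. Let $Y_0$ have law $\mu$, and let $\mathbf g$ be an independent standard Gaussian vector in $E$. The law $\sigma$ of $\omega_0=\pi_EY_0+\ell^{-1/2}\mathbf g$ is $\frac12$-strongly log-concave.

Given $\omega_0=\omega$, the law of $Y_0$ is proportional to $e^{\ell\omega\cdot y-\ell|\pi_Ey|^2/2}\mu$. Let $\tilde\mu[\omega]$ be the image of this law under $D$. It satisfies \eqref{eq:hess}, and it is proportional to $e^{\ell\omega\cdot y/L}\tilde\mu[0]$. Localize $\tilde\mu[\omega]$ with the same Brownian motion $B$. Denote the barycenters by $\tilde a_t(\omega)$ and the covariances by $\tilde\Sigma_t$, and put $u_t(\omega)=D^{-1}\tilde a_t(\omega)$.

Changing $\omega$ only changes the initial point $\ell\omega/L$ in the equation for the tilt. So \eqref{eq:lip} and Gronwall's lemma show that $\tilde a_t$ is $L$-Lipschitz in $\omega$. Hence
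\begin{equation}\label{eq:ulip}
u_t\text{ is $L$-Lipschitz and $\pi_Eu_t$ is $1$-Lipschitz in }\omega .
\end{equation}

Let $Z$ be a Brownian motion in $E$, independent of $B$. Let $\sigma_s$ be the localization of $\sigma$ driven by $Z$, and from now on let $\omega$ be its limit point. Put $Y=\lim_{t\to\infty}u_t(\omega)$. Then $(\omega,Y)$ has the law of $(\omega_0,Y_0)$, and $u_t=\EE[Y\mid\omega,\calF_t]$.

\smallskip\noindent\emph{Step 2: the cost of the coupling.}
Let
\[
e_t=(Y-u_t)-(X-a_t)=\int_t^\infty(D^{-1}\tilde\Sigma_v-\Sigma_v)\dd B_v .
\]
We claim that
\begin{equation}\label{eq:breg}
\EE\,\nabla U(X)\cdot(X-Y)\lesssim n\log R,\qquad\EE|e_t|^2\lesssim t^{-1}n\log R .
\end{equation}
By \eqref{eq:Pi} and It\^o's isometry,
\[
\EE\,\nabla U(X)\cdot(X-Y)=\int_0^\infty\EE\Tr\big(\Pi_t(\Sigma_t-\tilde\Sigma_t)\big)\dd t+\int_0^\infty\EE\Tr\big(\Pi_t(I-D^{-1})\tilde\Sigma_t\big)\dd t .
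\]
The second integrand is at most $nR^2(t+R^2)^{-1}(t+1)^{-1}$ in modulus, so the second integral is $O(n\log R)$.

For the first integral put $\Delta_t=\EE\Tr(\Sigma_t-\tilde\Sigma_t)$. By \eqref{eq:mart}, its integrand equals
\[
\Delta_t+\frac t2\Delta_t'-\frac t2\EE\|\Sigma_t-\tilde\Sigma_t\|_\HS^2 .
\]
Both covariances lie between $(t+R^2)^{-1}I$ and $(t+1)^{-1}I$, so $t\Delta_t\to0$. Integrating by parts and using \eqref{eq:ent}, we get
\[
\int_0^\infty\Big(\Delta_t+\frac t2\Delta'_t\Big)\dd t=\frac12\int_0^\infty\Delta_t\dd t=h(\mu)-\EE h(\tilde\mu[\omega])=\mathcal I-n\log L ,
\]
where $\mathcal I$ is the mutual information of $Y_0$ and $\omega_0$. Since $\Sigma\le I$, we have $\mathcal I\le\frac n2\log(1+\ell)=n\log L$. Therefore
\[
\EE\,\nabla U(X)\cdot(X-Y)+\frac12\int_0^\infty t\,\EE\|\Sigma_t-\tilde\Sigma_t\|_\HS^2\dd t\lesssim n\log R .
\]
The first term is non-negative, because $U$ is convex and $\EE U(X)=\EE U(Y)$. Also $\|(I-D^{-1})\tilde\Sigma_t\|_\HS^2\le nt^{-2}$. Both parts of \eqref{eq:breg} follow.

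\smallskip\noindent\emph{Step 3: correlating two time scales.}
Put $T=R^2$. We apply \eqref{eq:mart} to $\sigma$, with $B$ fixed, and obtain
\begin{equation}\label{eq:rep}
u_T(\omega)-a_T=b+\int_0^\infty C_s\dd Z_s,\qquad C_s=\Cov_{\sigma_s}(u_T,\omega),
\end{equation}
where $b$ is $\calF_T$-measurable. By \eqref{eq:ulip} and the Poincar\'e inequality for $\sigma_s$, we have $\|C_s\|\le2L$.

For $t\in[T,2T]$ let
\[
s(t)=\frac{t-T}{LT},\qquad\tilde Z_t=\sqrt{LT}\,Z_{s(t)},\qquad K_t=\frac{C_{s(t)}}{2L}.
\]
For $\e\in[0,1]$ define $B^\e$ by $\mathrm dB^\e=\mathrm dB$ outside $[T,2T]$, and by
\[
\mathrm dB^\e_t=\e K_t\dd\tilde Z_t+(I-\e^2K_tK_t^*)^{1/2}\dd B_t\qquad\text{on }[T,2T].
\]
By L\'evy's criterion, $B^\e$ is a Brownian motion in the filtration generated by $B$ and $\tilde Z$. A superscript $\e$ will refer to the localization of $\mu$ driven by $B^\e$. Since $K_t$ is a contraction of rank at most $n$, It\^o's formula and \eqref{eq:lip} give
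\[
\frac{\mathrm d}{\mathrm dt}\EE|\theta_t^\e-\theta_t|^2\le\frac2{1+t}\EE|\theta_t^\e-\theta_t|^2+2n\mathbf 1_{[T,2T]}(t).
\]
Thus $\EE|\theta_t^\e-\theta_t|^2\le(1+t)^2n/T$, and $\EE|X^\e-X|^2\le n/T$ by \eqref{eq:lip}.

Consider
\[
\Lambda=\EE\big(\nabla U(X^\e)-\nabla U(X)\big)\cdot(u_T-a_T).
\]
We first compute $\Lambda$ from \eqref{eq:rep} and \eqref{eq:Pi}. The term $b$ contributes nothing, since $B^\e=B$ up to time $T$. The stochastic integral in \eqref{eq:rep} has mean zero given $B$, so it is orthogonal to $\nabla U(X)$. Its part with $s>1/L$ has mean zero given $B$ and $(Z_s)_{s\le1/L}$, so that part is orthogonal to $\nabla U(X^\e)$. The remaining part is $2L(LT)^{-1/2}\int_T^{2T}K_t\dd\tilde Z_t$. It\^o's isometry gives
\[
\Lambda=\frac{\e R}{2L^{3/2}}\cdot\frac1T\int_T^{2T}\EE\|(\Pi_t^\e)^{1/2}C_{s(t)}\|_\HS^2\dd t .
\]

We next bound $\Lambda$ from above. By convexity and \eqref{eq:hess},
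\begin{align*}
\nabla U(X^\e)\cdot(Y-X^\e)&\le U(Y)-U(X^\e),\\
\nabla U(X^\e)\cdot(X^\e-X)&\le U(X^\e)-U(X)+\tfrac12R^2|X^\e-X|^2 .
\end{align*}
Adding and taking expectations gives $\EE\,\nabla U(X^\e)\cdot(Y-X)\le n/2$. Since $u_T-a_T=Y-X-e_T$, we obtain from \eqref{eq:breg} that
\[
\Lambda\le\frac n2+\EE\,\nabla U(X)\cdot(X-Y)+R^2\,\EE\big(|X^\e-X||e_T|\big)\lesssim n\log R .
\]
Consequently, for $\e\in(0,1]$,
\begin{equation}\label{eq:corr}
\frac1T\int_T^{2T}\EE\|(\Pi_t^\e)^{1/2}C_{s(t)}\|_\HS^2\dd t\lesssim\frac{L^2n}{\e R}.
\end{equation}

\smallskip\noindent\emph{Step 4: removing the correlation.}
Let $\beta^\e=(B^\e_t-B_T)_{T\le t\le2T}$. This is a Brownian motion independent of $\calF_T$. Given $\calF_T$ and $Z$, it is Gaussian with mean $\e\int K\dd\tilde Z$ and with independent increments of covariance $(I-\e^2K_tK_t^*)\dd t$. The same is true of $\e\beta^1+\sqrt{1-\e^2}\beta'$, where $\beta'$ is a Brownian motion independent of everything else.

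Write $\EE[C_{s(t)}\mid\calF_T,\beta^1]=\Phi_t(\beta^1)$, suppressing the dependence on $\calF_T$. It follows that
\[
\EE[C_{s(t)}\mid\calF_T,\beta^\e]=\mathcal O_\e\Phi_t(\beta^\e),\qquad\text{where}\quad\mathcal O_\e\Phi(\beta)=\EE_{\beta'}\Phi\big(\e\beta+\sqrt{1-\e^2}\beta'\big).
\]
The matrix $\Pi^\e_t$ is a function of $(B_v)_{v\le T}$ and $\beta^\e$, and this function does not depend on $\e$. So by Jensen's inequality
\begin{equation}\label{eq:jensen}
\EE\|\Pi_t^{1/2}\mathcal O_\e\Phi_t(\beta^0)\|_\HS^2\le\EE\|(\Pi_t^\e)^{1/2}C_{s(t)}\|_\HS^2 .
\end{equation}

The Mehler operator $\mathcal O_\e$ multiplies the $m$-th Wiener chaos by $\e^m$. Let $N=\lceil1/\eta\rceil$. The $N$-th difference
\[
\sum_{j=0}^N(-1)^j\binom Nj\mathcal O_{j/(NL)}
\]
annihilates the chaoses of order less than $N$, so it has norm at most $2^NL^{-N}\lesssim R^{-1}$ on $L^2$. Its term with $j=0$ gives $\mathcal O_0\Phi_t=\EE_ZC_{s(t)}$, where $\EE_Z$ is the expectation in $Z$ alone. We estimate the terms with $j\ge1$ by \eqref{eq:corr} and \eqref{eq:jensen}. For the difference itself we use $\Pi_t\le I$ and $\|\Phi_t\|_\HS^2\le4L^2n$. We conclude that for some non-random $t\in[T,2T]$ the $\calF_T$-measurable map $A'=\EE_ZC_{s(t)}$ satisfies $\EE\|\Pi_t^{1/2}A'\|_\HS^2\lesssim L^3n/R$. By \eqref{eq:Pi},
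\begin{equation}\label{eq:Aprime}
\EE\Tr\big(A'^*\nabla^2U(X)A'\big)\lesssim L^3Rn .
\end{equation}

\smallskip\noindent\emph{Step 5: conclusion.}
With $s=s(t)\le1/L$ define
\[
A=\EE_Z\Cov_{\sigma_s}(u_R,\omega).
\]
This map is $\calF_R$-measurable, and the two norm bounds follow from \eqref{eq:ulip}. Since $\Cov(\sigma_s)\le2I$, any function $\phi$ of $\omega$ satisfies
\begin{equation}\label{eq:bessel}
\|\EE_Z\Cov_{\sigma_s}(\phi,\omega)\|_\HS^2\le2\sigma(|\phi|^2).
\end{equation}
Now $u_T-u_R=(a_T-a_R)+(e_R-e_T)$, and $a_T-a_R$ does not depend on $\omega$. Hence \eqref{eq:bessel} and \eqref{eq:breg} give $\EE\|A'-A\|_\HS^2\lesssim R^{-1}n\log R$. By \eqref{eq:hess}, we may therefore replace $A'$ by $A$ in \eqref{eq:Aprime}. Conditioning on $\calF_R$ and adding $R\|A\|_\HS^2\le4L^2Rn$ proves \eqref{eq:cost}.

Finally, for $\xi\in E$,
\[
A^*\xi=\EE\Cov(\sigma_s)\xi+\EE_Z\Cov_{\sigma_s}\big(\omega,\xi\cdot(u_R-\omega)\big).
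\]
By \eqref{eq:mart}, the first term is within $4s|\xi|$ of $\Cov(\sigma)\xi=\pi_E\Sigma\xi+\ell^{-1}\xi$. The variable $\xi\cdot(u_R-\omega)$ is a conditional expectation of $\xi\cdot(Y-\omega)$, which is a centered Gaussian of variance $|\xi|^2/\ell$. By \eqref{eq:bessel}, the second term has $L^q$ norm $\lesssim|\xi|/L$. This proves \eqref{eq:approx}.
\end{proof}

\subsection{A splitting of the covariance}
We now combine all subspaces. In the next statement $\sE$ is small on each fixed vector, $\sT$ sees only directions of small Fisher information, and $\sN$ is small on average.

\begin{proposition}\label{prop:split}
For $\tau\in[R,2R^2]$ there are $\calF_R$-measurable matrices with $\Sigma^2=\sE+\sT+\sN$ such that, for all $\xi\in\RR^d$ and $q\in[2,\infty)$,
\begin{align}
\|\sE\|&\lesssim\log R,&\big(\EE|\sE\xi|^q\big)^{1/q}&\lesssim L^{-1}(\log R)|\xi|,\label{eq:E}\\
\|\sT\|&\le4L,&\sT J\sT^*&\le16L^2\tau I,\label{eq:T}\\
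\|\sN\|&\lesssim L,&\EE\,\sN^*\sN&\lesssim L^7R\tau^{-1}I .\label{eq:N}
\end{align}
\end{proposition}

\begin{proof}
Let $\pi_\le$ be the spectral projection of $J$ for the interval $[0,\tau]$, and let $\pi_>=I-\pi_\le$. We shall find $\calF_R$-measurable matrices $\calE\ge4L^{-2}I$ and $\calB\ge0$ with
\begin{equation}\label{eq:pair}
\begin{gathered}
\Sigma^2\le\calE+16L^2\pi_\le+\calB,\\
\|\calE\|\lesssim\log R,\qquad\big(\EE\langle\calE\xi,\xi\rangle^q\big)^{1/q}\lesssim L^{-2}(\log R)|\xi|^2,
\end{gathered}
\end{equation}
and $\EE\calB\lesssim L^7R\tau^{-1}I$.

This suffices. Indeed, let $\mathcal K=\calE+16L^2\pi_\le+\calB$ and put
\[
\sE=\Sigma^2\mathcal K^{-1}\calE,\qquad\sT=16L^2\Sigma^2\mathcal K^{-1}\pi_\le,\qquad\sN=\Sigma^2\mathcal K^{-1}\calB .
\]
The matrices $\Sigma\mathcal K^{-1/2}$, $\mathcal K^{-1/2}\calE^{1/2}$, $4L\mathcal K^{-1/2}\pi_\le$ and $\mathcal K^{-1/2}\calB^{1/2}$ are contractions. So $\sE$, $\sT$, $\sN$ are obtained from $\calE^{1/2}$, $4L\pi_\le$, $\calB^{1/2}$ by multiplying on the left by contractions. This gives all the stated bounds, the one for $\|\sN\|$ by subtraction.

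The conditions \eqref{eq:pair}, with fixed constants, define a convex set of pairs $(\calE,\calB)$. By the separation theorem it is therefore enough to find, for each non-random positive definite $H$, a pair satisfying \eqref{eq:pair} and
\begin{equation}\label{eq:dual}
\EE\Tr(H\calB)\lesssim L^7R\tau^{-1}\Tr H .
\end{equation}

Let $h_1\ge\dots\ge h_d$ be the eigenvalues of $H$, and put $h_i=0$ for $i>d$. For $0\le j\le\lceil\log_2d\rceil$ let $F_j$ be the span of the first $\min(2^j,d)$ eigenvectors, and put $F_j=\{0\}$ for $j<0$. Let $m=\lceil\log_22R\rceil$, and let $\pi_j$ be the projection onto $F_j\ominus F_{j-m}$. Then $\sum_j\pi_j\le mI$.

Let $A_j$ be given by Proposition \ref{prop:level} for the subspace $F_j+\Sigma F_j$, and set
\[
\calE_j=(A_j^*-\Sigma)\pi_j,\qquad\calE=4L^{-2}I+4\sum_j\calE_j^*\calE_j .
\]
Then $\|\calE_j\|\le3$, and $\calE_j\xi$ has $L^q$ norm $\lesssim L^{-1}|\pi_j\xi|$ by \eqref{eq:approx}. So $\calE$ satisfies the second line of \eqref{eq:pair}.

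Let $\xi\perp F_{j-m}$ and $\xi'=\pi_{F_j^\perp}\xi$. Then $\xi=\pi_j\xi+\xi'$, and
\[
\Sigma\xi=A_j^*\pi_>\xi+A_j^*\pi_\le\xi+(\Sigma-A_j^*)\xi'-\calE_j\xi .
\]
We have $|A_j^*\pi_>\xi|\le L^{-1}|\xi|$ on a subspace of codimension at most $L^2\|\pi_>A_j\|_\HS^2\le L^2\tau^{-1}\Tr(A_j^*JA_j)$. Put $S=\Sigma^2-\calE-16L^2\pi_\le$. It follows that
\[
\langle S\xi,\xi\rangle\le36L^2|\pi_{F_j^\perp}\xi|^2
\]
on a subspace of codimension at most
\[
n_j=\dim F_{j-m}+L^2\tau^{-1}\Tr(A_j^*JA_j).
\]
By \eqref{eq:cost} and the choice of $m$, we have $\EE n_j\lesssim L^5R\tau^{-1}2^j$.

By the min-max principle, $H^{1/2}SH^{1/2}$ has at most $n_j$ eigenvalues above $36L^2h_{2^j+1}$. It has none above $h_1$. Define
\[
\calB=H^{-1/2}\big(H^{1/2}SH^{1/2}\big)_+H^{-1/2},
\]
where the subscript denotes the positive part. Then $\calB\ge S$, which is the first line of \eqref{eq:pair}. Moreover,
\[
\Tr(H\calB)=\Tr\big(H^{1/2}SH^{1/2}\big)_+\le36L^2\Big(n_0h_1+\sum_{j\ge1}n_jh_{2^{j-1}+1}\Big).
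\]
Since $h_1+\sum_{j\ge1}2^jh_{2^{j-1}+1}\lesssim\Tr H$, we obtain \eqref{eq:dual}.
\end{proof}

\section{Weighted estimates}\label{sec:4}

\subsection{Strongly log-concave measures}

\begin{proposition}\label{prop:key}
For $\varrho>1$ and $\delta\in(0,1/2)$ there is an integer $k\ge1$ with the following property. If $R\ge2$, and $\mu$ satisfies \eqref{eq:hess} and has covariance $\Sigma$, then
\[
\Big\|\widehat\mu(\xi)\big(|\Sigma\xi|/R\big)^{4k}e^{-|\xi|^2/(2R^2)}\Big\|_{\mu*\gamma_{R^{-2}},\varrho}\lesssim R^{-1/2+\delta}.
\]
\end{proposition}

\begin{proof}
Take $\eta=\delta/5$ in Section \ref{sec:3}. Let $\tau_i=2^iR$ for $0\le i\le i_*$, where $i_*\lesssim\log R$ is the first index with $\tau_{i_*}\ge R^2+R$. For $0<i<i_*$ let $\Sigma^2=\sE_i+\sT_i+\sN_i$ be the splitting at level $\tau_i$. At the two ends take $\sN_0=\Sigma^2$ and $\sT_{i_*}=\Sigma^2$, with the other matrices equal to zero. Then \eqref{eq:E}--\eqref{eq:N} hold for all $i$.

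Let $\mathfrak q,\mathfrak e_i,\mathfrak t_i,\mathfrak n_i$ be the quadratic forms in $\xi$ of the matrices $\Sigma^2,\sE_i,\sT_i,\sN_i$, each divided by $R^2$. With $\mathfrak g_i=\sum_{v=0}^{k-1}\mathfrak q^{k-1-v}\mathfrak e_i^v$ we have
\[
\mathfrak q^k=\mathfrak e_i^k+\mathfrak t_i\mathfrak g_i+\mathfrak n_i\mathfrak g_i,\qquad\mathfrak n_0\mathfrak g_0=\mathfrak q^k,\qquad\mathfrak n_{i_*}=0 .
\]
Telescoping gives
\begin{align*}
\mathfrak q^{2k}&=\sum_{i=1}^{i_*}\mathfrak q^k\big(\mathfrak n_{i-1}\mathfrak g_{i-1}-\mathfrak n_i\mathfrak g_i\big)\\
&=\sum_{i=1}^{i_*}\Big(\mathfrak n_{i-1}\mathfrak g_{i-1}(\mathfrak e_i^k+\mathfrak t_i\mathfrak g_i)-\mathfrak n_i\mathfrak g_i(\mathfrak e_{i-1}^k+\mathfrak t_{i-1}\mathfrak g_{i-1})\Big).
\end{align*}
Since $\widehat\mu=\EE\widehat{\mu_R}$, it suffices to estimate, for $|i-j|=1$, the multipliers
\[
\mathfrak m_1=e^{-|\xi|^2/(2R^2)}\,\EE\big[\widehat{\mu_R}\,\mathfrak n_i\mathfrak g_i\mathfrak e_j^k\big],\qquad
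\mathfrak m_2=e^{-|\xi|^2/(2R^2)}\,\EE\big[\widehat{\mu_R}\,\mathfrak n_i\mathfrak t_j\mathfrak g_i\mathfrak g_j\big].
\]
Write $\nu=\mu*\gamma_{R^{-2}}$.

By Lemma \ref{lem:w}(i)--(iii), $\|\mathfrak m_1\|_{\nu,\sqrt\varrho}\lesssim L(\log R)^{2k}$. By \eqref{eq:E}, $\sup|\mathfrak m_1|\lesssim L^{1-k}(\log R)^{2k}$. So Lemma \ref{lem:w}(iv) gives $\|\mathfrak m_1\|_{\nu,\varrho}\lesssim R^{-1}$ once $k$ is large in terms of $\varrho$ and $\delta$. We fix such a $k$.

For $\mathfrak m_2$ we integrate by parts. Let $\rho=\nabla U(X)+RX-\theta_R$ be the gradient of the potential of $\mu_R$ at $X$. Then $\EE[\rho\otimes\rho\mid\calF_R]=J$, and
\[
\langle\sT_j\xi,\xi\rangle\,\widehat{\mu_R}(\xi)=\sqrt{-1}\;\EE\big[(\xi\cdot\sT_j\rho)\,e^{-\sqrt{-1}\,\xi\cdot X}\bigm|\calF_R\big].
\]
Put $s=1/(4R^2)$. For real $f$ let $\Psi=\nabla\gamma_{2s}*(\mathfrak g_i\mathfrak g_jf)$, which is an $\calF_R$-measurable vector field, and let
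\[
\Phi(x)=\EE\big[\sT_j\rho\otimes\sN_i^*\Psi(x-X)\big].
\]
Up to sign, $\mathfrak m_2f=R^{-4}\Div\Div\gamma_{2s}*\Phi$.

For a non-random matrix $\Theta$ with $\|\Theta\|_\HS=1$ we have $\langle\Theta,\Phi(x)\rangle=\EE[\sN_i\Theta^*\sT_j\rho\cdot\Psi(x-X)]$. By \eqref{eq:T} and \eqref{eq:N},
\[
\EE|\sN_i\Theta^*\sT_j\rho|^2\le16L^2\tau_j\,\EE\|\sN_i\Theta^*\|_\HS^2\lesssim L^9R\,\tau_j/\tau_i\lesssim L^9R .
\]
Hence $|\Phi(x)|^2\lesssim L^9R\,\EE|\Psi(x-X)|^2$.

For each outcome, Lemma \ref{lem:w}(iii) shows that $f\mapsto\Psi(\cdot-X)$ has norm $\lesssim R(\log R)^{2k}$ with respect to the translate of $\gamma_{2s}$ by $X$. Since $X$ has law $\mu$, Jensen's inequality gives
\[
\int|\Phi|^2w\lesssim L^9R^3(\log R)^{4k}\int|f|^2\,W_{\mu*\gamma_{2s},\varrho}w .
\]
The two divergences cost a factor $R^2$ and supply the remaining Gaussian. Thus
\[
\|\mathfrak m_2\|_{\nu,\varrho}\lesssim L^{9/2}(\log R)^{2k}R^{-1/2}.
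\]
Summing the $O(\log R)$ terms completes the proof.
\end{proof}

\subsection{General convex bodies}
We write $\mu_G$ as a mixture of measures, each strongly log-concave in its own Euclidean structure. Only estimates for one frequency at a time are needed.

\begin{lemma}\label{lem:mix}
There are a random matrix $0<Q\le I$ and a random probability measure $\mu'$, proportional to $e^{\theta\cdot y-\langle Qy,y\rangle/2}\mu_G$ for some random $\theta$, such that $\EE\mu'=\mu_G$ and, for $\xi\ne0$ and $q\ge1$,
\begin{equation}\label{eq:mom}
\EE\langle Q^{-1}\xi,\xi\rangle^q\lesssim|\xi|^{2q},\qquad\EE\langle\Cov(\mu')\xi,\xi\rangle^{-q}\lesssim|\xi|^{-2q}.
\end{equation}
\end{lemma}

\begin{proof}
We use localization with a control matrix, as in \cite{El}. In this proof $\mu_t$ is proportional to $e^{\theta_t\cdot y-\langle Q_ty,y\rangle/2}\mu_G$, with barycenter $a_t$ and covariance $\Sigma_t$, where
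\[
\mathrm d\theta_t=\Gamma_ta_t\dd t+\Gamma_t^{1/2}\dd B_t,\qquad\mathrm dQ_t=\Gamma_t\dd t,\qquad\Gamma_t=(I+\Sigma_t)^{-1},
\]
and $\theta_0=0$, $Q_0=0$. The coefficients are Lipschitz because $G$ is bounded. By It\^o's formula, $\mathrm d\mu_t(\phi)=\Cov_{\mu_t}(\phi,y)\Gamma_t^{1/2}\dd B_t$. In particular $\EE\mu_t=\mu_G$, and $v_t=\langle\Sigma_t\xi,\xi\rangle$ satisfies
\[
\mathrm dv_t=-|\Gamma_t^{1/2}\Sigma_t\xi|^2\dd t+\Cov_{\mu_t}\big((\xi\cdot(y-a_t))^2,y\big)\Gamma_t^{1/2}\dd B_t .
\]
The drift lies in $[-v_t,0]$. The diffusion coefficient has norm $\lesssim v_t$, by $\Gamma_t^{1/2}\Sigma_t\Gamma_t^{1/2}\le I$ and the comparison of moments for $\mu_t$. So It\^o's formula and Gronwall's lemma give $\EE v_t^{\pm q}\lesssim|\xi|^{\pm2q}$ for $t\le1$.

Take $\mu'=\mu_1$ and $Q=Q_1$. By operator convexity of the inverse, $Q^{-1}\le I+\int_0^1\Sigma_t\dd t$, and \eqref{eq:mom} follows.
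\end{proof}

For $\kappa\ge0$, call a measure \emph{$\kappa$-admissible} if it has the form
\[
\nu=\EE[\mu'*\gamma_\Gamma],\qquad0\le\Gamma\le\kappa Q^{-1},
\]
where $\Gamma$ is a random matrix, possibly on an extension of the probability space. The measure $\mu_G$ is $0$-admissible. Mixtures of $\kappa$-admissible measures are $\kappa$-admissible. By \eqref{eq:decay} and \eqref{eq:mom}, a $\kappa$-admissible measure satisfies
\begin{equation}\label{eq:four}
|\widehat\nu(\xi)|\lesssim|\xi|^{-1},\qquad\int|\xi\cdot y|^q\dd\nu(y)\lesssim|\xi|^q\quad(q\ge1).
\end{equation}

For an integer $m$ define $\psi_0(\xi)=1-(1-e^{-|\xi|^2/4})^m$ and
\[
\psi_j(\xi)=\big(1-e^{-4^{-j}|\xi|^2}\big)^m-\big(1-e^{-4^{-j-1}|\xi|^2}\big)^m,\qquad j\ge1 .
\]
Then $\sum_{j\ge0}\psi_j=1$, and $|\psi_j(\xi)|\lesssim\min(2^{-j}|\xi|,2^j|\xi|^{-1})^{2m}$ for $j\ge1$. The following is the precise form of \eqref{eq:idea}.

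\begin{proposition}\label{prop:LP}
Given $\varrho>1$, $\delta\in(0,1/2)$ and $\kappa$, there are $m$ and $\kappa'$ such that to every $\kappa$-admissible $\nu$ there corresponds a $\kappa'$-admissible $\nu'$ with
\[
\|\widehat\nu\psi_j\|_{\nu',\varrho}\lesssim2^{-(1/2-\delta)j}\qquad\text{for all }j\ge0 .
\]
\end{proposition}

\begin{proof}
It suffices to prove this with $2\delta/3$ in place of $\delta$, and with a measure $\nu_j'$ depending on $j$. Indeed, we may then take $\nu'$ proportional to $\sum_j2^{-\delta j/3}\nu'_j$ and use Lemma \ref{lem:w}(ii). The case $j=0$ is clear, since $\psi_0$ is a finite combination of Gaussians.

Let $j\ge1$. Let $k$ be given by Proposition \ref{prop:key} for $\varrho$ and $\delta/3$, and put
\[
\eta=\frac\delta{24k},\qquad R=2^{(1+\eta)j},\qquad s=4^{-(1-\eta)j}.
\]
Fix an outcome $(\mu',Q,\Gamma)$. In the coordinates $(Q/2)^{1/2}y$ the measure $\mu'$ is $2$-strongly log-concave, so its convolution with $\gamma_{R^{-2}}$ satisfies \eqref{eq:hess}. We apply Proposition \ref{prop:key} to this convolution and return to the original coordinates. With $|\xi|_Q^2=2\langle Q^{-1}\xi,\xi\rangle$, this gives
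\begin{equation}\label{eq:back}
\Big\|\widehat{\mu'}(\xi)\,e^{-|\xi|_Q^2/R^2}\big(\mathfrak p(\xi)/R^2\big)^{2k}\Big\|_{\mu'*\gamma_{4Q^{-1}/R^2},\varrho}\lesssim2^{-(1/2-\delta/3)j}.
\end{equation}
Here $\mathfrak p$ is the form $|\Sigma\xi|^2$ of the new coordinates. It satisfies
\[
\langle\Cov(\mu')\xi,\xi\rangle^2\,|\xi|_Q^{-2}\le\mathfrak p(\xi)\le|\xi|_Q^2 ,
\]
so $\EE\,\mathfrak p(\xi)^{-q}\lesssim|\xi|^{-2q}$ by \eqref{eq:mom}.

For $m\ge2k$ introduce the cutoff
\[
\chi=\Big(1-\big(1-e^{-|\xi|_Q^2/R^2}\big)^m\Big)\big(1-e^{-s\mathfrak p}\big)^m .
\]
The first factor is $e^{-|\xi|^2_Q/R^2}$ times a polynomial in this Gaussian. The second factor equals
\[
(s\mathfrak p)^{2k}\Big(\int_0^1e^{-vs\mathfrak p}\dd v\Big)^{2k}\big(1-e^{-s\mathfrak p}\big)^{m-2k}.
\]
Thus $\widehat{\mu'}\,\widehat{\gamma_\Gamma}\,\chi\psi_j$ is the product of three terms:
\begin{itemize}
\item the multiplier in \eqref{eq:back};
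\item the number $(sR^2)^{2k}=2^{\delta j/3}$;
\item a signed mixture, of total mass $\lesssim1$, of Gaussians with covariances $\lesssim Q^{-1}$.
\end{itemize}
By Lemma \ref{lem:w}(i) and (ii), its expectation has norm $\lesssim2^{-(1/2-2\delta/3)j}$ with respect to a $\kappa'$-admissible measure, where $\kappa'$ depends only on $\kappa$ and $m$.

The remainder is $\mathfrak m=\psi_j\,\EE[\widehat{\mu'}\,\widehat{\gamma_\Gamma}(1-\chi)]$. Expanding into Gaussians shows that $\|\mathfrak m\|_{\nu'',\sqrt\varrho}\lesssim1$ for another such measure $\nu''$. Moreover, $0\le1-\chi\lesssim(|\xi|_Q/R)^{2m}+(s\mathfrak p)^{-m}$, so
\[
|\mathfrak m(\xi)|\lesssim|\psi_j(\xi)|\Big((|\xi|/R)^{2m}+(s|\xi|^2)^{-m}\Big)\lesssim2^{-2\eta mj}.
\]
If $m$ is large in terms of $\varrho$ and $\eta$, Lemma \ref{lem:w}(iv) gives $\|\mathfrak m\|_{\nu'',\varrho}\lesssim2^{-j}$. We let $\nu'_j$ be the average of the two measures found.
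\end{proof}

\subsection{H\"older continuity in the dilation parameter}
Put
\[
\calM_{\nu,\varrho}w=\sup_{t\ne0}W_{\nu^{(t)},\varrho}w .
\]
Negative $t$ are included so that the next estimate holds for adjoints as well.

\begin{proposition}\label{prop:hold}
Given $\varrho>1$ and $\kappa$, there are $\beta>1/2$ and $\kappa'$ such that to every $\kappa$-admissible $\nu$ there corresponds a $\kappa'$-admissible $\nu'$ with
\[
\int\big|(\nu^{(t+h)}-\nu^{(t)})*f\big|^2w\lesssim(h/t)^{2\beta}\int|f|^2\,\calM_{\nu',\varrho}w
\]
for all $0<h\le t$ and all weights $w$.
\end{proposition}

\begin{proof}
Let $\vartheta=\varrho^{-1/2}<1$. Choose $\delta$ small and an integer $N$ large, so that $N(1-\vartheta)>1$ and
\[
\beta:=\frac N{N+1}\Big(1-\frac\vartheta2-\delta\vartheta\Big)\in\Big(\frac12,1\Big).
\]
Take $\nu'$ from Proposition \ref{prop:LP}, applied with the exponent $\sqrt\varrho$. Fix $w$, and let $\|\cdot\|_w$ be the operator norm from $L^2(\calM_{\nu',\varrho}w)$ to $L^2(w)$. Let $F(t)$ be the multiplier $\widehat\nu(t\xi)$ and $F_j(t)$ the multiplier $(\widehat\nu\psi_j)(t\xi)$. Then $F=\sum_jF_j$ and $\|F(t)\|_w\lesssim1$.

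Write $\Delta_hF(t)=F(t+h)-F(t)$, and let $t\ge1$ and $0<h\le1$. With respect to the average of the measures $\nu'^{(t+ih)}$, $0\le i\le N$, and the exponent $\sqrt\varrho$, the multiplier $\Delta_h^NF_j(t)$ has norm $\lesssim2^{-(1/2-\delta)j}$. By \eqref{eq:four}, we have $|F_j(t)|\lesssim2^{-j}$ and $|\partial_t^NF_j(t)|\lesssim2^{jN}$. So Lemma \ref{lem:w}(iv) gives
\[
\|\Delta_h^NF(t)\|_w\lesssim\sum_{j\ge0}2^{-(1/2-\delta)\vartheta j}\min\big(2^{-j},(2^jh)^N\big)^{1-\vartheta}\lesssim h^\beta .
\]
The same bound is trivial for $h>1$.

We lower the order of the difference by Marchaud's argument. Let $\Omega_i(h)=\sup_{t\ge1}\|\Delta_h^iF(t)\|_w$. The identity $\Delta_{2h}=(2+\Delta_h)\Delta_h$ implies
\[
\Omega_i(h)\le2^{-i}\Omega_i(2h)+C_i\,\Omega_{i+1}(h).
\]
Since $\Omega_i$ is bounded and $\beta<1$, iterating this shows that $\Omega_{i+1}(h)\lesssim h^\beta$ implies $\Omega_i(h)\lesssim h^\beta$ for each $i\ge1$. Hence $\Omega_1(h)\lesssim h^\beta$. This is the claim for $t=1$, and the general case follows by dilation.
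\end{proof}

\section{The bootstrap: proofs of Theorems \ref{thm:var}, \ref{thm:max} and \ref{thm:jump}}\label{sec:5}

By \eqref{eq:Poisson} and \eqref{eq:compare}, all three theorems follow from the next proposition applied to $\nu=\mu_G$. (The case $p=\infty$ of Theorem \ref{thm:max} is trivial.)

\begin{proposition}\label{prop:final}
For every $p\in(1,\infty)$, every $\kappa$ and every $\kappa$-admissible $\nu$,
\begin{equation}\label{eq:final}
\|\calV_\nu f\|_{L^p}\lesssim_{p,\kappa}\|f\|_{L^p}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\varrho>1$, to be chosen below. Take $\beta$ and $\nu'$ from Proposition \ref{prop:hold}, and put $\e=(\beta-1/2)/2$. Let $\mathbf T$ be the $\ell^2$-valued convolution operator with components
\[
\nu*f-P_1f\qquad\text{and}\qquad2^{\e l}\big(\nu^{(1+(k+1)2^{-l})}-\nu^{(1+k2^{-l})}\big)*f,\quad l\ge0,\ 0\le k<2^l .
\]
Let $\mathbf T_n$ be its dilate by $2^n$. By \eqref{eq:RM} and the Cauchy--Schwarz inequality,
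\begin{equation}\label{eq:VT}
\calV_\nu f\lesssim\Big(\sum_{n\in\ZZ}|\mathbf T_nf|^2\Big)^{1/2}.
\end{equation}

Put
\[
\calM w=\calM_{\nu',\varrho}w+\calM_{\nu,\varrho}w+\sup_{t>0}(P_tw^\varrho)^{1/\varrho}.
\]
Each component of $\mathbf T_n$, and the adjoint of each component, maps $L^2(\calM w)$ to $L^2(w)$. The norm is $\lesssim1$ for the first component and $\lesssim2^{(\e-\beta)l}$ for the others. Since $1+2\e<2\beta$, the squares of these norms are summable. Thus, uniformly in $n$,
\begin{equation}\label{eq:two}
\int|\mathbf T_nf|^2w\lesssim\int|f|^2\calM w,\qquad\int\frac{|\mathbf T_nf|^2}{\calM w}\lesssim\int\frac{|f|^2}w ,
\end{equation}
where the second inequality comes from the adjoints by duality.

\smallskip\noindent\emph{The case $p=2$.}
Taking $w=1$ shows that the multiplier of the component $(l,k)$ is $O(2^{(\e-\beta)l})$. By \eqref{eq:four} it is also $O(2^{\e l}\min(|\xi|,|\xi|^{-1}))$, and the multiplier of the first component is $O(\min(|\xi|,|\xi|^{-1}))$. So the multiplier of $\mathbf T$ has $\ell^2$ norm $\lesssim\min(|\xi|,|\xi|^{-1})^c$ for some $c=c(\beta)\in(0,1)$. By Plancherel's theorem,
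\begin{equation}\label{eq:L2}
\Big\|\Big(\sum_n|\mathbf T_nS_{n+j}f|^2\Big)^{1/2}\Big\|_{L^2}\lesssim2^{-c|j|/2}\|f\|_{L^2},\qquad j\in\ZZ .
\end{equation}
Summing in $j$, with any choice of $\varrho$, proves \eqref{eq:final} for $p=2$.

\smallskip\noindent\emph{The inductive step.}
Let $H(p_0)$ be the following statement: for every $s>p_0$ and every $\kappa$, the maximal operators $f\mapsto\sup_{t>0}|\nu^{(t)}*f|$ of all $\kappa$-admissible measures have norm $\lesssim_{s,\kappa}1$ on $L^s$. Admissible measures are absolutely continuous, so such a bound extends from Schwartz functions to $L^s$. By the case $p=2$, \eqref{eq:compare} and interpolation with $L^\infty$, the statement $H(2)$ holds. We claim that
\begin{equation}\label{eq:step}
H(p_0)\quad\text{implies \eqref{eq:final} whenever}\quad|2/p-1|<1/p_0 .
\end{equation}

Let $p\ne2$ be in this range. Choose $p_1$ in the same range so that $p$ lies strictly between $2$ and $p_1$. Define $s>p_0$ by $1/s=|2/p_1-1|$, and choose $\varrho>1$ with $s/\varrho>p_0$. By $H(p_0)$ and \eqref{eq:Poisson}, the operator $\calM$ is bounded on $L^s$.

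For a sequence of functions $(g_n)$ write
\[
g=\Big(\sum_n|g_n|^2\Big)^{1/2},\qquad\tilde g=\Big(\sum_n|\mathbf T_ng_n|^2\Big)^{1/2}.
\]
We show that $\|\tilde g\|_{L^{p_1}}\lesssim\|g\|_{L^{p_1}}$. We may assume that $g$ is bounded. We may also use \eqref{eq:two} for bounded $w\ge0$, by adding a constant to $w$ and letting it tend to zero.

If $p_1>2$, then $s=(p_1/2)'$, and the first inequality in \eqref{eq:two} gives
\[
\int\tilde g^2w\lesssim\int g^2\calM w\lesssim\|g\|_{L^{p_1}}^2\|w\|_{L^s}.
\]
The bound follows by duality. If $p_1<2$, then $s=p_1/(2-p_1)$. Take $w=g^{2-p_1}$. H\"older's inequality and the second inequality in \eqref{eq:two} give
\[
\|\tilde g\|_{L^{p_1}}^2\le\|\calM w\|_{L^s}\int\frac{\tilde g^2}{\calM w}\lesssim\|g\|_{L^{p_1}}^{2-p_1}\int g^{p_1}=\|g\|_{L^{p_1}}^2 .
\]

We apply this bound to $g_n=S_{n+j}f$ and use the Littlewood--Paley inequality in \eqref{eq:Poisson}. Interpolation with \eqref{eq:L2} yields
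\[
\Big\|\Big(\sum_n|\mathbf T_nS_{n+j}f|^2\Big)^{1/2}\Big\|_{L^p}\lesssim2^{-c'|j|}\|f\|_{L^p}
\]
for some $c'>0$. Summing in $j$ and using \eqref{eq:VT} proves \eqref{eq:step}.

By \eqref{eq:compare} and interpolation with $L^\infty$, it follows from \eqref{eq:step} that $H(p_0)$ implies $H\big(2p_0/(p_0+1)\big)$. Starting from $H(2)$, we obtain $H\big(2^i/(2^i-1)\big)$ for every $i\ge1$. Every $p\in(1,\infty)$ satisfies $|2/p-1|<1-2^{-i}$ for some $i$, so \eqref{eq:step} proves \eqref{eq:final} after finitely many steps.
\end{proof}

\end{document}
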